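\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Box crossings and absence of percolation for random lemniscates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The random lemniscates of Lerario and Lundberg converge locally to the set where the quotient of two independent Gaussian entire functions has modulus $1$. We prove that this set satisfies the Russo--Seymour--Welsh estimates: it crosses a large rectangle of any fixed shape with probability bounded away from $0$ and $1$. Its components are therefore bounded, and their connection probabilities decay polynomially. A lemniscate of degree $n$ typically has no giant nodal domain, and contains nests of depth at least $c\log n$. The model is not Gaussian, is analytic, and has no known positive association. The proof uncovers an independent monotone percolation process inside it.
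\end{abstract}

\maketitle

\section{Introduction}

\subsection{Random lemniscates}

Let $p_n$ and $q_n$ be independent copies of the polynomial $\sum_{k\le n} g_k\sqrt{\binom nk}z^k$, where the $g_k$ are independent standard complex Gaussians. Lerario and Lundberg \cite{LL} studied the rotation invariant random curve
\[
\Gamma_n=\{|p_n/q_n|=1\}
\]
on the Riemann sphere. Kabluchko and Wigman \cite{KW} proved that its expected number of components is asymptotic to a positive multiple of $n$. They did so through the scaling limit
\[
\Gamma=\{z\in\C:|\Psi(z)|=1\},\qquad \Psi=G_1/G_2,
\]
where $G_1,G_2$ are independent copies of the Gaussian entire function $\sum_k g_kz^k/\sqrt{k!}$. The law of $\Gamma$ is invariant under the isometries of the plane. The components of the complement of a lemniscate are called its \emph{nodal domains}.

\subsection{Background and statement of the main results}

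The method of Nazarov and Sodin \cite{NS09}, on which \cite{KW} is built, counts components by discarding the large ones. It does not decide whether one of them is unbounded, or whether one nodal domain occupies a fixed part of the sphere. Following Bogomolny and Schmit \cite{BS}, one expects large nodal components to behave like the interfaces of critical percolation.

For Gaussian fields with nonnegative covariance much of this picture is established. Alexander \cite{Al} proved that the nodal lines are bounded. Beffara and Gayet \cite{BG} obtained box-crossing estimates for the Bargmann--Fock field, and Beliaev, Muirhead and Wigman \cite{BMW} for the Kostlan ensemble. These works rest on positive association (the FKG inequality), as does the general theorem of K\"ohler-Schindler and Tassion \cite{KT}. Without positive association, Beffara and Gayet \cite{BG2} treated small perturbations of lattice models. Muirhead, Rivera and Vanneuville \cite{MRV} treated Gaussian fields at nonzero levels, and left the boundedness of the nodal lines as a conjecture.

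None of these results applies to $\Gamma$, for which we know of no positive association. Moreover, $\Psi$ cannot be changed in a disc without being changed everywhere, and by Liouville's theorem the only way to increase $|\Psi|$ pointwise is to multiply $\Psi$ by a constant. Our main result is that the box-crossing estimates hold nonetheless.

\begin{theorem}\label{thm:rsw}
For every $\lambda>0$ there are $c,R_0>0$ such that, for all $R\ge R_0$,
\[
c\le \P\big[\text{a path in }\Gamma\cap([0,\lambda R]\times[0,R])\text{ joins the left and right sides}\big]\le 1-c .
\]
The same holds with $\{|\Psi|>1\}$ or $\{|\Psi|<1\}$ in place of $\Gamma$.
\end{theorem}

Let $\pi(R)$ be the probability that a component of $\Gamma$, or a nodal domain, meets both the unit disc and the circle $\{|z|=R\}$.

\begin{theorem}\label{thm:plane}
Almost surely, all components of $\Gamma$ and all nodal domains are bounded. There are $c,C>0$ such that
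\[
c/R\le\pi(R)\le CR^{-c},\qquad R\ge2 .
\]
Almost surely, for all large $R$, at least $c\log R$ components of $\Gamma$ in $\{|z|<R\}$ surround the origin.
\end{theorem}

\begin{theorem}\label{thm:sphere}
There are $c,C>0$ such that the expected area of the largest nodal domain of $\Gamma_n$ is at most $Cn^{-c}$. For each point $x$ of the sphere, with probability tending to $1$, the cap of radius $n^{-1/3}$ about $x$ contains at least $c\log n$ components of $\Gamma_n$ that surround $x$.
\end{theorem}

We do not prove box-crossing estimates for $\Gamma_n$ at macroscopic scales, and we do not address percolation of $\{|\Psi|>t\}$ for $t<1$.

\subsection{Outline of the paper}

We set up the notation and state the three propositions from which the theorems follow.

\subsubsection{Cells and their states}
Put
\[
F_\alpha=e^{-|z|^2/2}G_\alpha,\qquad F=(F_1,F_2),\qquad H=|F_1|^2-|F_2|^2,
\]
so that $\Gamma=\{H=0\}$ almost surely. A path is \emph{positive} if $H>0$ on it, and \emph{negative} if $H<0$. Crossings and circuits are positive unless stated otherwise, and rectangles are crossed lengthwise. By symmetry and planar duality, a square is crossed from left to right with probability $1/2$.

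Fix a large absolute constant $a$, and let $b=2a+2$. The \emph{cells} are the closed squares of the grid $b\Z^2$, and $c_j$ is the centre of the cell $j$. Let $B(j,r)$ be the union of the cells whose centres are within $\ell^\infty$-distance $r$ of $c_j$. The \emph{scales} are the numbers $2^kr_*$, $k\ge0$, where $r_*=128b$.

The zeros of $H$ divide the boundary of a cell into positive and negative arcs. The \emph{state} of the cell consists of the signs at its corners, the number of zeros on each edge, and the partition of the positive arcs according to their connections inside the cell. An event determined by the states of finitely many cells is \emph{increasing} if it is preserved when the partitions are made coarser. Crossings of rectangles made of cells are examples.

\subsubsection{Switches}

\begin{proposition}\label{prop:switch}
The field $F$ can be realised as a function of i.i.d.\ variables $\xi_j=(\zeta_j,\eta_j)$, indexed by the cells, where $\eta_j\in\{-1,0,1\}$ is independent of $\zeta_j$ and $\P[\eta_j=\pm1]=p>0$. There is a set $\cS$ of cells, called \emph{switches}, which is determined by $\zeta$ and almost surely has the following properties.
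\begin{enumerate}
\item[(i)] When the variables $(\eta_j)_{j\in\cS}$ vary, nothing changes in the states except the partitions of the switches. The partition of $j\in\cS$ depends only on $\eta_j$, and becomes weakly coarser as $\eta_j$ increases.
\item[(ii)] If $\eta_j=1$ along a chain of adjacent switches, then their union contains a positive path from any given edge of the first to any given edge of the last.
\end{enumerate}
\end{proposition}

Let $\omega=(\zeta,(\eta_j)_{j\notin\cS})$ be the \emph{environment}, and write $\P_\omega$ for the conditional probability given $\omega$. Under $\P_\omega$ the variables $(\eta_j)_{j\in\cS}$ are independent. Thus, with $V(E)=-\log\P_\omega[E]$, the Harris inequality gives
\begin{equation}\label{eq:harris}
V(E\cap E')\le V(E)+V(E')
\end{equation}
for increasing events $E,E'$. It gives the same for two decreasing events.

\subsubsection{Estimates in a fixed environment}
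The inequality \eqref{eq:harris} would be useless if crossings were decided by the environment. We show in two steps that they are not. Let $\cC^\pm(j,r)$ be the event that $B(j,2r)\setminus B(j,r)$ contains a circuit of the indicated sign surrounding $B(j,r)$.

\begin{proposition}\label{prop:circuit}
There is $\kappa>0$ such that, for every $\eps>0$ and all sufficiently large scales $r$,
\[
\P\big[V(\cC^\pm(j,r))>\eps r\big]\le e^{-\kappa r}.
\]
\end{proposition}

It is essential that $\kappa$ does not depend on $\eps$. Call an event \emph{admissible of size $s$} if it is the existence of a positive path from $I$ to $J$ inside $Q$, where $Q$ is a rectangle of cells with aspect ratio at most $10$, and $I,J$ are segments on opposite sides of $Q$, each made of at least $s$ edges.

\begin{proposition}\label{prop:quenched}
For all $q,\delta\in(0,1)$ there are $\theta,s_0>0$ such that every admissible event $A$ of size $s_0$ with $\P[A]\ge q$ satisfies
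\[
\P\big[\P_\omega[A]\ge\theta\big]\ge1-\delta .
\]
\end{proposition}

Proposition \ref{prop:switch} is proved in Section \ref{sec:prop}, and the theorems in Section \ref{sec:main}. The proofs of Propositions \ref{prop:circuit} and \ref{prop:quenched} are postponed to Section \ref{sec:env}.

Several ideas come from earlier work. Nazarov and Sodin \cite{NS20} extracted independent local choices from a rigid field in order to bound a variance from below. Ahlberg, Griffiths, Morris and Tassion \cite{AGMT} applied the Efron--Stein inequality to conditional crossing probabilities in Voronoi percolation. Comparing influences by local modifications goes back to Aizenman and Grimmett \cite{AG}. The need for modifications that cost less than the rarity of a defect also arises in \cite{DGRS}. The geometric argument of Section \ref{sec:main} is Tassion's \cite{Ta}.

\section{Properties of the random meromorphic function}\label{sec:prop}

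In this section the constants $c,C$ do not depend on $a$.

\subsection{White noise representation}

Let $W_1,W_2$ be independent complex white noises on $\C$. A comparison of covariances shows that we may take
\[
F_\alpha(z)=\pi^{-1/2}\int e^{z\bar w-|z|^2/2-|w|^2/2}\,W_\alpha(dw).
\]
The kernel has modulus $e^{-|z-w|^2/2}$. Let $K_j(z)=e^{z\bar c_j-|z|^2/2-|c_j|^2/2}$. By the mean value property, the component of $(W_1,W_2)$ along $K_j\mathbf 1_{\{|w-c_j|\le1/2\}}$ contributes $Z_jK_j$ to $F$, where $Z_j$ is a nondegenerate Gaussian vector in $\C^2$. The rest of the noise in the cell contributes an independent Gaussian field $Y_j$. Hence
\[
F=\sum_j(Y_j+Z_jK_j).
\]

Let $Z_j^{1}$ be uniform on $\{(v_1,v_2):e^{a^2/2}\le|v_1|\le e^{a^2/2}+1,\ |v_2|\le1\}$, and define $Z_j^{-1}$ likewise with the coordinates exchanged. For $p=p(a)$ small enough, we can write $Z_j=Z_j^{\eta_j}$ with a suitable $Z^0_j$, whose density is at most twice that of $Z_j$. Set $\zeta_j=(Y_j,Z_j^{-1},Z_j^0,Z_j^1)$, with independent entries.

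We call $Z_j^{\pm1}K_j$ a \emph{bump}. Its modulus is about $e^{(a^2-|z-c_j|^2)/2}$, so it dominates the field inside the circle $|z-c_j|=a$ and is negligible outside. All constructions below are invariant in law under translations of the grid, quarter turns, and the exchange of $F_1$ and $F_2$ combined with $\eta\mapsto-\eta$.

We use the covariant derivatives $D=\partial-\bar z/2$ and $\bar D=\bar\partial+z/2$, and put $\|F\|_z=|F(z)|+|DF(z)|+|\bar DF(z)|$. Our fields satisfy $\bar DF=0$, so that
\[
\partial H=\overline{F_1}DF_1-\overline{F_2}DF_2 .
\]
Define
\[
N_j=|Z_j^0|+\sup_z e^{\dist(z,j)^2/4}\sum_{k\le2}|D^kY_j(z)| .
\]
The usual bounds on Gaussian suprema give $\P[N_j>t]\le Cb^2e^{-ct^2}$. For any value of $\eta_j$,
\begin{equation}\label{eq:tail}
\|Y_j+Z_j^{\eta_j}K_j\|_z\le C(N_j+e^{a^2/2})e^{-\dist(z,j)^2/4}.
\end{equation}
On any cell, the bumps of all the other cells add up to $O(a^2e^{-a})$, together with their first two derivatives.

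\subsection{Stability}

A zero of $H$ is \emph{degenerate} if it is a vertex of the grid, or lies on an edge along which the derivative of $H$ vanishes, or is a critical point of $H$. Along a smooth family of fields without degenerate zeros in a cell, the state of that cell is constant. We say that $F$ is \emph{$\tau$-stable} at $z$ if no smooth perturbation $f$ with $\|f\|_z\le\tau$ makes $z$ a degenerate zero. Write $F^{j,r}$ for the sum of the contributions of the cells in $B(j,3r)$.

\begin{lemma}\label{lem:small}
Let $r$ be a scale and $0<\tau<1$. The probability that $N_i\le r$ throughout $B(j,3r)$, while for some choice of $\eta$ the field $F^{j,r}$ is not $\tau$-stable somewhere in $B(j,2r)$, is at most $3^{C(r/b)^2}r^8\tau$.
\end{lemma}

\begin{proof}
Fix $\eta$ and write $F$ for $F^{j,r}$. The jets $(F,DF)\in\C^4$ that give a degenerate zero form a real algebraic cone $\Sigma$. Its codimension is $m=3$ in the interior of a cell, $m=2$ on an edge, and $m=1$ at a vertex. If $F$ is not $\tau$-stable at $z$, then its jet is within $C\tau$ of $\Sigma$. Indeed, the effect of $\bar Df$ on $\partial H$ can be reproduced by a change in $Df$ of the same size.

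Condition on the noise in the discs $\{|w-c_i|\le1/2\}$ and on the $Z$'s. The jet at a fixed point is then Gaussian, with covariance bounded above and below. By Wongkew's theorem \cite{Wo}, the $\tau$-neighbourhood of an algebraic set of codimension $m$ and bounded degree meets any unit ball in volume at most $C\tau^m$. The jet is therefore within $C\tau$ of $\Sigma$ with probability at most $C\tau^m$.

At an unstable point $|F_1|$ and $|F_2|$ are nearly equal, so every bump has modulus $O(r)$ there. The covariant derivatives of the jet are then $O(r^3)$ within distance $1/r$ of this point. As $\Sigma$ is invariant under multiplication by a phase, the jet is within $C\tau$ of $\Sigma$ at the nearest point of a net of mesh $\tau/r^3$ in the same cell, edge or vertex. A union bound over these nets gives $Cr^8\tau$. It remains to sum over $\eta$.
\end{proof}

Define the \emph{defect} $\cD(j,r)$ as the event that $N_i>r$ for some $i$ in $B(j,3r)$, or that for some $\eta$ the field $F^{j,r}$ is not $e^{-r^2/100}$-stable throughout $B(j,2r)$. It depends only on $\zeta$ in $B(j,3r)$. For $a$ large, Lemma \ref{lem:small} gives
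\begin{equation}\label{eq:defect}
\P[\cD(j,r)]\le e^{-cr^2}.
\end{equation}
Suppose that no $\cD(j,r')$ with $r'\ge r$ occurs. By \eqref{eq:tail}, for every $\eta$, the cells outside $B(j,3r)$ contribute at most $e^{-r^2/5}$ in total on $B(j,2r)$. Consequently,
\begin{equation}\label{eq:stable}
F\text{ is }\tfrac12e^{-r^2/100}\text{-stable on }B(j,2r)\text{ for every }\eta .
\end{equation}
In particular, almost surely there are no degenerate zeros for any $\eta$.

\subsection{Proof of Proposition \ref{prop:switch}: constructing the switches}

Put $\mu=a^{-9/10}$ and $w=20a^{-1}\log a$. Let $\widehat H$ be the function $H$ formed from $F^{j,r_*}$ with $\eta\equiv0$. We declare $j$ a switch if no defect $\cD(j,r)$ occurs and the following conditions hold.
\begin{enumerate}
\item[(S1)] $N_i\le\log a$ throughout $B(j,3r_*)$.
\item[(S2)] For every $\eta$, the field $F^{j,r_*}$ is $a^{-10}$-stable on $B(j,2r_*)$.
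\item[(S3)] No point with $\big||z-c_j|-a\big|\le2a^{-2/5}$ has both $|\widehat H|\le3\mu$ and $|\nabla\widehat H|\le2\sqrt\mu$.
\item[(S4)] For each of the four neighbours $i$ of $j$, there are two segments, parallel to $c_i-c_j$, which span the gap between the discs of radius $a+w$ about $c_j$ and $c_i$. On one of them $\widehat H\ge1$, and on the other $\widehat H\le-1$.
\end{enumerate}

These four conditions depend only on $\zeta$ in $B(j,3r_*)$, and they hold with probability tending to $1$ as $a\to\infty$. This is clear for (S1), and follows from Lemma \ref{lem:small} for (S2). For the other two we may use the original Gaussian law, since $\eta\equiv0$ on $B(j,3r_*)$ with probability at least $1/2$.

Under (S1), a failure of (S3) gives $|\widehat H|\le C\mu$ and $|\nabla\widehat H|\le C\sqrt\mu$ at a point of a net of mesh $\sqrt\mu/(\log a)^3$. The net has $O(a^{3/5}\mu^{-1}(\log a)^6)$ points. Given the value of the field, $\partial\widehat H$ is a complex Gaussian with variance of order $|F|^2$. Each point therefore contributes $O(\mu^2\log a)$, and the total is $o(1)$.

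For (S4), the gap contains $a^{1/4}$ candidate segments of length at most $3$, at mutual distances at least $a^{1/4}$. Each satisfies $\widehat H\ge2$ with probability bounded below. Truncating the noise makes these trials independent, with an error $o(1)$. The same applies to $\widehat H\le-2$.

\medskip
Now let $j$ be a switch, and use coordinates in which $c_j=0$. Fix the other $\eta_i$ arbitrarily. Let $F^0$ and $F^1=F^0+f$ be the fields with $\eta_j=0$ and $\eta_j=1$, and let $H^0,H^1$ be the corresponding functions. On the cell, $F^0$ and its first two covariant derivatives are $O(\log a)$, and $H^0$ is within $e^{-a/2}$ of $\widehat H$ in $C^1$. Moreover, $|f_2|\le e^{-a^2/3}|f_1|$. We have $|f_1|\ge a^{18}$ on $\{|z|\le a-w\}$, so $H^1>0$ on this \emph{inner disc}. On $\{|z|\ge a+w\}$ we have $\|f\|_z\le a^{-18}$.

\medskip
\emph{Claim. If $|z_0|=a+w$ and $H^0(z_0)\ge\mu$, then a path in $\{H^1>0\}\cap\{|z|\le a+w\}$ joins $z_0$ to the inner disc.}

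Since $w(\log a)^2=o(\mu)$, we have $H^0\ge\mu/2$, and hence $|F_1^0|^2\ge\mu/2$, within distance $4w$ of $z_0$. In this neighbourhood $g=\log(F_1^0/f_1)$ is holomorphic, and
\[
g'=\bar z+DF_1^0/F_1^0=\bar z_0(1+o(1)).
\]
Move along the circle $|z|=a+w$, by at most $7/a$, to a point where $\operatorname{Im}g\in2\pi\Z$. On this arc $H^1>0$, because $f$ is negligible. Next follow the level line of $\operatorname{Im}g$ in the direction of decreasing $\operatorname{Re}g$. This line is nearly radial, and it reaches the inner disc within length $3w$. On it $F_1^0/f_1>0$, so
\[
|F_1^1|=|F_1^0|+|f_1|>|F_2^0|+|f_2|\ge|F_2^1|.
\]
The claim follows.

\medskip
Let $\chi$ be a smooth cutoff equal to $1$ on $\{|z|\le a+w\}$ and to $0$ on $\{|z|\ge a+2w\}$, with $|\nabla\chi|\le a$. Put $F'=F^0+\chi f$. By (S2), and by \eqref{eq:stable} at larger distances, no degenerate zero appears on the segment from $F^1$ to $F'$. These two fields thus give every cell the same state. Since $F'=F^0$ outside $\{|z|\le a+2w\}$, only the partition of $j$ can depend on whether $\eta_j$ is $0$ or $1$.

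Suppose that a path in $\{H^0>0\}$ joins two boundary arcs inside the cell. Move it for time $\mu$ along the vector field
\[
\chi_1(z)\,\chi_2(H^0)\,\nabla H^0/|\nabla H^0|^2 .
\]
Here the cutoff $\chi_1$ equals $1$ for $||z|-a|\le a^{-2/5}$, the cutoff $\chi_2$ equals $1$ on $[-\mu,\mu]$, and both vanish outside the doubled ranges. By (S3), points move by at most $\sqrt\mu=o(a^{-2/5})$. The new path is still in $\{H^0>0\}$, and it has $H^0\ge\mu$ wherever $||z|-a|\le2w$. It is therefore positive for $F'$ outside $\{|z|<a+w\}$. If it meets the circle $|z|=a+w$, the claim lets us replace the part between its first and last visits by a positive detour through the inner disc. Thus the partition for $\eta_j=1$ is coarser than that for $\eta_j=0$.

By symmetry, $\eta_j=-1$ makes the partition of the negative arcs coarser. By planar duality, it makes that of the positive arcs finer. This proves (i) for finitely many changes. By \eqref{eq:stable}, changes that are all sufficiently remote do not affect a given cell, so (i) holds in general.

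Finally, the segments in (S4) keep their sign for all $\eta$. The claim joins their endpoints to the inner discs of the switches with $\eta=1$. This proves (ii). \qed

\subsection{Chains of switches and localisation}

\begin{lemma}\label{lem:chain}
If $a$ is large enough, the event $E$ of crossing a rectangle of $m\times n$ cells, $m\ge n$, satisfies
\[
\P[V(E)>2m\log(1/p)]\le Cme^{-n}.
\]
\end{lemma}

\begin{proof}
A cell $j$ that is not a switch has a \emph{witness} of some scale $r$: either $\cD(j,r)$, or a failure of (S1)--(S4), with $r=r_*$. This event depends on $\zeta$ in $B(j,3r)$ and has probability at most $\delta^{(r/b)^2}$, where $\delta\to0$ as $a\to\infty$.

Suppose that half of a given set of $k$ cells are not switches. Selecting witnesses greedily, largest first, we obtain a family with disjoint boxes $B(j,3r)$ and $\sum(r/b)^2\ge ck$. By independence, the probability of this is at most
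\[
\delta^{ck/2}\Big(1+\sum_{l\ge1}\delta^{l/2}\Big)^k\le(8e)^{-k}.
\]
Sum over the self-avoiding paths of cells, with diagonal steps allowed, that join the two long sides. With probability at least $1-Cme^{-n}$, each such path contains at least $n/2$ switches. By Menger's theorem there are then $n/2$ disjoint lengthwise chains of switches, and one of them has at most $2m$ cells. Apply Proposition \ref{prop:switch}(ii).
\end{proof}

From now on $a$ is fixed, and constants may depend on it.

\begin{lemma}\label{lem:local}
Let $E$ be determined by the states of a finite set $U$ of cells, and let $r$ be a scale. There are random variables, depending only on $\xi$ in $\bigcup_{j\in U}B(j,3r)$, that agree with $\mathbf 1_E$ and $\P_\omega[E]$ unless some $\cD(j,r')$ occurs with $j\in U$ and $r'\ge r$. This exception has probability at most $C|U|e^{-cr^2}$.
\end{lemma}

\begin{proof}
Outside the exception, \eqref{eq:stable} shows that discarding all other cells leaves the states in $U$ unchanged, for every $\eta$. Also, $\cS\cap U$ is then determined by (S1)--(S4) and the defects of scales less than $r$. To obtain $\P_\omega[E]$ it suffices, by Proposition \ref{prop:switch}(i), to average over $\eta_j$ for $j\in\cS\cap U$. The probability bound follows from \eqref{eq:defect}.
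\end{proof}

\section{Proof of Theorems \ref{thm:rsw}--\ref{thm:sphere}}\label{sec:main}

\subsection{Gluing}

In this subsection and the next, lengths are integers, measured in cells. Proposition \ref{prop:quenched} with $\delta=1/(2m)$, combined with \eqref{eq:harris}, gives the following substitute for the FKG in\-equal\-ity. For every $q$ and $m$ there is $c>0$ such that any $m$ admissible events of sufficiently large size, each of probability at least $q$, occur together with probability at least $c$.

Overlapping horizontal crossings can be joined by vertical crossings of squares, so we obtain:

\begin{enumerate}
\item[(G)] Suppose that a rectangle of width $s$ and aspect ratio at least $1.1$ is crossed with probability at least $q$, and that $s$ is large in terms of $q$ and $\Lambda$. Then every rectangle with sides in $[s,\Lambda s]$ is crossed with probability at least $c(q,\Lambda)>0$. The same bound holds for a circuit in $[-2t,2t]^2\setminus(-t,t)^2$, for $s\le t\le\Lambda s$.
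\end{enumerate}

Call $s$ \emph{$q$-good} if a $4s\times s$ rectangle is crossed with probability at least $q$. Fix a large $s_1\ge20$, and $\theta>0$, for which Proposition \ref{prop:quenched} holds with $q=\delta=1/10$.

\subsection{Proof of Theorem \ref{thm:rsw}}

We follow \cite{Ta}. In the square $[-t,t]^2$, let $U_t(\alpha)$ be the event that the left side is joined to $\{t\}\times[\alpha,t]$, and $M_t(\beta)$ the event that it is joined to $\{t\}\times[0,\beta]$. By reflection symmetry,
\[
\P[U_t(\alpha)]+\P[M_t(\alpha)]\ge1/4 .
\]
Let $\alpha_t$ be the largest $\alpha\le4t/5$ with $\P[U_t(\alpha)]\ge1/10$. Put $\beta_t=t$ if $\alpha_t=\lfloor4t/5\rfloor$, and $\beta_t=\alpha_t+1$ otherwise. Then
\begin{equation}\label{eq:M}
\P[M_t(\beta)]\ge3/20\quad\text{for }\beta_t\le\beta\le t,\qquad\text{and}\qquad \alpha_t\ge\tfrac45\beta_t-1 .
\end{equation}
Throughout, $t$ is large.

\medskip
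\emph{Step 1. There is $c_1>0$ such that, if $\alpha_t\ge s\ge s_1$, then some integer in $[t,C(t/s)^Ct]$ is $c_1$-good.}

Let $t_0=t$ and $t_{k+1}=\lfloor3t_k/2\rfloor$. As long as $\beta_{t_{k+1}}>2\alpha_{t_k}$, \eqref{eq:M} gives $\alpha_{t_{k+1}}\ge1.55\,\alpha_{t_k}$. Since $\alpha_{t_k}\le t_k$, this stops after $O(1+\log(t/s))$ steps. We thus find $u=t_k$ and $v=t_{k+1}$ with $\alpha:=\alpha_u\ge s_1$ and $\beta:=\min(2\alpha,v)\ge\beta_v$.

Consider $U_u(\alpha)$, its three reflections in the axes, and a vertical crossing of $[-u,u]^2$. Together they produce a connected positive set $X$ in this square that meets each vertical side at a height $\ge\alpha$ and at a height $\le-\alpha$. Add the translate of $M_v(\beta)$ whose target is $\{u\}\times[-\alpha,\beta-\alpha]$, and its mirror image in the vertical axis.

The path given by the translate stays to the left of the line $x=u$. It starts outside the square and ends between two points of $X$ on that line, so it meets $X$. The same holds for the mirror image. The seven events therefore give a crossing of a rectangle of length $4v-2u\ge2.66v$ and width at most $2.21v$. They occur together with probability at least $(3/10)\theta^7$. Now apply (G).

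\medskip
\emph{Step 2. Arbitrarily large good integers exist.}

Suppose that $\alpha_t<s$, where $s_1\le s\le t/2$. Then $\P[M_t(s)]\ge3/20$. Consider this event, its mirror image in the line $x=t$, and a circuit in $(t,0)+([-2s,2s]^2\setminus(-s,s)^2)$. Together they give a crossing of a $4t\times2t$ rectangle.

For $s=s_1$, Lemma \ref{lem:chain} shows that the circuit has $V\le Cs_1$ with probability at least $9/10$. The crossing then has probability at least $(7/10)\theta^2e^{-Cs_1}$, and $2t$ is $c_2$-good for some $c_2>0$ independent of $t$. If instead $\alpha_t\ge s_1$, Step 1 applies. Hence there are arbitrarily large $c_3$-good integers, where $c_3=\min(c_1,c_2)$.

\medskip
\emph{Step 3. There is $\Lambda$ such that, if $s$ is large and $c_3$-good, then $\alpha_t\ge s$ for some $t\in[10s,\Lambda s]$.}

Suppose not. Build the circuit of Step 2 from four $4s\times s$ rectangles. That construction and (G) then show that, for each $t\in[10s,\Lambda s]$, the annulus $[-4t,4t]^2\setminus(-2t,2t)^2$ contains a circuit with probability at least $c_4>0$. Here $c_4$ does not depend on $\Lambda$.

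By Lemma \ref{lem:local}, these events for $t=10^is$ are independent, up to an error that vanishes as $s\to\infty$. Take $\Lambda$ large and $T=\Lambda s$. With probability at least $99/100$, a circuit within distance $T/2$ of $(T,0)$ surrounds the target of $M_T(s)$. This circuit and $M_T(s)$ together imply $U_T(s)$. So
\[
\P[U_T(s)]\ge3/20-1/100>1/10,
\]
that is, $\alpha_T\ge s$. This is a contradiction.

\medskip
By Steps 1 and 3, each large $c_3$-good $s$ is followed by another in $[10s,Cs]$. By (G), all large rectangles of any fixed shape are crossed with probability bounded below. The same holds for negative paths, by symmetry.

A positive crossing of the lower third of a rectangle and a negative crossing of its upper third force $\Gamma$ to cross between them. These two events are asymptotically independent by Lemma \ref{lem:local}, which gives the lower bound for $\Gamma$. The upper bounds hold because a vertical negative crossing blocks both $\Gamma$ and positive paths, and likewise with the signs exchanged. \qed

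\subsection{Proof of Theorem \ref{thm:plane}}

Let $O_r$ be the event $\cC^+(j,r)\cap\cC^-(j,4r)$, where $j$ is a cell containing the origin. By the preceding subsection and Lemma \ref{lem:local}, $\P[O_r]\ge c$ for large scales $r$. On $O_r$, a component of $\Gamma$ between the two circuits surrounds the origin. Moreover, neither $\Gamma$ nor a nodal domain can cross both circuits.

Along $r=64^kr_*$, the events $O_r$ agree with independent events, up to errors of probability at most $Cr^2e^{-cr^2}$. The strong law of large numbers gives the lower bound $c\log R$ for the number of nested components, and hence the boundedness of all components and domains. Using only the scales in $[\sqrt R,R/100]$ gives $\pi(R)\le CR^{-c}$.

Finally, a crossing of a square of side $2R$ starts in one of $O(R)$ unit discs. This gives $\pi(R)\ge c/R$. \qed

\subsection{Proof of Theorem \ref{thm:sphere}}

By rotation invariance we may take $x$ to be $z=0$. In the variable $\sqrt n\,z$, the variance of the $k$-th coefficient of $p_n$ is that of $G_1$ multiplied by $\prod_{i<k}(1-i/n)$. For $k\le n^{1/3}$ this factor is $1+O(k^2/n)$. The relative entropy of these coefficients is therefore $O(n^{-1/3})$. By Pinsker's inequality, we can couple $(p_n,q_n)$ with $(G_1,G_2)$ so that they agree with probability $1-O(n^{-1/6})$.

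On discs of radius $O(n^{1/7})$, the remaining terms are $O(e^{-cn^{1/3}})$ outside an event of superpolynomially small probability. By \eqref{eq:defect} and \eqref{eq:stable}, all cells within distance $n^{1/7}$ of the origin then have the same states in the two models, with probability $1-O(n^{-1/6})$.

The events $O_r$ now give the nested components. They also show that two points at spherical distance at least $n^{-1/3}$ lie in the same nodal domain with probability at most $Cn^{-c}$. Integrating over pairs of points, we find that the sum of the squared areas of the nodal domains has expectation at most $Cn^{-c}$. Jensen's inequality completes the proof. \qed

\section{Proof of Propositions \ref{prop:circuit}--\ref{prop:quenched}:\\ dismissing the environment}\label{sec:env}

\subsection{Cheap circuits: Proof of Proposition \ref{prop:circuit}}

By symmetry it suffices to treat positive circuits. Lengths are measured in cells, and we omit integer parts. Write $S(x,m)=x+[-m,m]^2$ and $e=(1,0)$.

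\begin{lemma}\label{lem:sub}
If $E_n$ is the event of crossing a $3n\times n$ rectangle, then $V(E_n)/n\to0$ in probability.
\end{lemma}

\begin{proof}
Let $A_n$ be the event that a positive path in $S(0,3n)$ joins $S(0,\sqrt n)$ to $S(ne,\sqrt n)$. By Lemma \ref{lem:chain} there is $C_0$ such that, outside an event of probability $Cne^{-\sqrt n}$, we have $V(A_n)\le C_0n$, and a circuit in $S(0,2\sqrt n)\setminus S(0,\sqrt n)$ has $V\le C_0\sqrt n$. Put
\[
y_n=\min(V(A_n)/n,C_0),\qquad m_n=\E[y_n].
\]

Let $N\to\infty$ and $n=N^{2/3}$. Place $\lfloor N/n\rfloor$ consecutive translates of $A_n$ along the horizontal axis, and join them by such circuits. Complete the chain by crossing a strip of length at most $2n$. These events imply $A_N$. By Lemma \ref{lem:local}, the translates of $y_n$ agree with a sequence of bounded range of dependence, with probability $1-o(1)$. Hence \eqref{eq:harris} and Chebyshev's inequality give
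\begin{equation}\label{eq:lln}
y_N\le m_n+o(1)\quad\text{with probability }1-o(1).
\end{equation}

Next fix a small $\delta>0$. A square of side $2N$ is crossed with probability $1/2$. Stop such a crossing when it first reaches Euclidean distance $N$ from its starting point, and locate its two endpoints to precision $\delta N/4$. By the invariance of $H$ under isometries, $S(0,\delta N)$ is joined to $S(Ne,\delta N)$ inside $S(0,3N)$ with probability at least $q=q(\delta)>0$. This event therefore has $V\le\log(2/q)$ with probability at least $q/2$.

Surround each of these two squares by a circuit in the annulus of radii $\delta N$ and $2\delta N$. Join each circuit to the corresponding square of radius $\sqrt N$ by crossing a strip. By Lemma \ref{lem:chain}, these additions have total $V$ at most $C\delta N$, with probability $1-o(1)$. Thus $y_N\le C\delta$ with probability at least $q/3$, for large $N$. Together with \eqref{eq:lln}, this gives
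\[
m_N\le(1-q/3)\,m_n+(q/3)\,C\delta+o(1).
\]
Hence $\limsup m_n\le C\delta$, and since $\delta$ is arbitrary, $m_n\to0$.

To finish, repeat the chaining that gave \eqref{eq:lln} along the midline of a $3N\times N$ rectangle, continuing slightly beyond both ends.
\end{proof}

Let $N=r/b$ and $n=\sqrt N$. The annulus of $\cC^+(j,r)$ contains $cN/n$ concentric \emph{lanes} at mutual distances at least $10n$. Each lane consists of $m\asymp N/n$ overlapping rectangles of dimensions $3n\times n$ or $n\times3n$, whose crossings together form a circuit.

Replace the values of $V$ for these rectangles by the local versions from Lemma \ref{lem:local}, at a scale between $nb/2$ and $nb$. This changes nothing outside an event of probability $CN^2e^{-cn^2}\le e^{-cN}$. The lanes become independent, and the variables within a lane have bounded range of dependence.

Fix $\eps'>0$. Say that a lane \emph{fails} if one of its rectangles has $V>6n\log(1/p)$, or if more than $\eps'm$ of them have $V>\eps'n$. The first alternative has probability at most $Cmne^{-n}$, by Lemma \ref{lem:chain}. The second has probability at most $2^m\gamma_n^{\eps'm/C}$, where $\gamma_n\to0$ by Lemma \ref{lem:sub}. Since $m\asymp n$, a lane fails with probability at most $e^{-n/2}$, once $N$ is large in terms of $\eps'$.

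All lanes therefore fail with probability at most $e^{-cN}$, where $c$ does not depend on $\eps'$. If some lane does not fail, then \eqref{eq:harris} gives $V(\cC^+(j,r))\le C\eps'N$. \qed

\subsection{Influence of the environment: Proof of Proposition \ref{prop:quenched}}

Let $A$ be admissible of size $s_0$, with rectangle $Q$. For $0<\theta<1/3$ put
\[
u=\P_\omega[A],\qquad\varphi=\log(u+\theta),\qquad L=\log(1/\theta).
\]
We shall prove that
\begin{equation}\label{eq:var}
\Var\varphi\le CL+o(1)L^2,
\end{equation}
where $C$ is independent of $A$ and $\theta$, and $o(1)\to0$ as $s_0\to\infty$, uniformly in $A$ and $\theta$.

This suffices. Indeed, $\P[u\ge q/2]\ge q/2$, so for $\theta<q/4$
\[
\Var\varphi\ge(q/2)\,\P[u<\theta]\,\log^2\big(q/(4\theta)\big).
\]
To make $\P[u<\theta]\le\delta$, choose first $\theta$ small and then $s_0$ large.

\subsubsection{The radius of a cell}
We return to Euclidean units. Take $\kappa$ from Proposition \ref{prop:circuit}, put $\eps=\kappa/2000$, and let $r_0$ be a large scale. Call a scale $r>r_0$ \emph{bad} for the cell $x$ if one of the following holds:
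\begin{itemize}
\item $\cD(j,r)$ occurs for some $j$ in $B(x,10r)$;
\item the local version of $\P_\omega[\cC^+(x,r)]$ or of $\P_\omega[\cC^-(x,r)]$, given by Lemma \ref{lem:local} at scale $r$, is less than $e^{-\eps r}$.
\end{itemize}
This event depends only on $\xi$ in $B(x,16r)$, and has probability at most $3e^{-\kappa r}$. Let $\rho=\rho(x)$ be the largest bad scale, or $r_0$ if there is none. By Lemma \ref{lem:local},
\begin{equation}\label{eq:rings}
\P_\omega[\cC^\pm(x,R)]\ge e^{-\eps R}\quad\text{for all scales }R>\rho(x).
\end{equation}

Let $A_R^+$ be the event that $A$ holds after all of $B(x,R)$ is declared positive. Let $A_R^-$ be the event that $A$ is realised using only cells outside $B(x,R)$. Both are increasing, both depend only on the states outside $B(x,R)$, and $A_R^-\subset A\subset A_R^+$. Put
\[
u_R^\pm=\P_\omega[A_R^\pm],\qquad \Delta_R(x)=\frac{u_R^+-u_R^-}{u_R^++\theta}\in[0,1].
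\]
Note that $\Delta_R(x)$ is nondecreasing in $R$, and vanishes if $B(x,R)$ misses $Q$.

\begin{lemma}\label{lem:same}
Let $r\ge r_0$ be a scale. Suppose that $\xi$ and $\xi'$ agree outside $B(x,r)$, and that $\rho(x)\le r$ for both. Then they give the same values of $u^\pm_{16r}$.
\end{lemma}

\begin{proof}
Let $j$ lie outside $B(x,4r)$, and let $r'$ be a scale. Either $B(j,3r')$ misses $B(x,r)$, or else $r'>r$ and $j$ lies in $B(x,10r')$. In the second case $\cD(j,r')$ occurs in neither configuration. So the two sets of switches agree outside $B(x,4r)$, and we may couple the two conditional laws so that the variables $\eta_j$ agree there.

The resulting fields differ only through cells of $B(x,4r)$, all of which have $N_i\le2r$. By \eqref{eq:tail}, for each scale $r'\ge16r$ the difference is at most $e^{-r'^2/10}$ on $B(x,2r')\setminus B(x,r')$. By \eqref{eq:stable}, the states outside $B(x,16r)$ coincide.
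\end{proof}

\subsubsection{Comparison with the switches}
Call $(x,R)$ \emph{irregular} if $B(x,2R)$ meets $Q$, and either contains one of the segments $I,J$ or has side at least half the shorter side of $Q$. For a given $R$ there are at most $CR^2$ irregular cells $x$, and there are none unless $R\ge cs_0$. For a regular pair,
\begin{equation}\label{eq:shield}
A_R^+\cap\cC^+(x,R)\subset A,\qquad A\cap\cC^-(x,R)\subset A_R^- .
\end{equation}
For the first inclusion, suppose that $B(x,R)$ meets $Q$. Some component $\gamma$ of the part of the circuit lying in $Q$ separates $B(x,R)\cap Q$ from $Q\setminus B(x,2R)$. A path that enters the region cut off by $\gamma$ can be rerouted along $\gamma$. If the path ends in that region, then the corresponding target meets $\gamma$, since it is not contained in $B(x,2R)$. For the second inclusion, a positive path realising $A$ leaves $B(x,2R)$ and cannot cross the negative circuit.

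For $j\in\cS$ let $I_j=\P_\omega[A\mid\eta_j=1]-\P_\omega[A\mid\eta_j=-1]$, and let $I_j=0$ otherwise. Then $\E_\omega[\mathbf 1_A\eta_j]=pI_j$ for $j\in\cS$. For a unit vector $(t_j)$, the sum $\sum_{j\in\cS} t_j\eta_j$ is subgaussian with parameter $1$. Its integral over $A$ is therefore at most $u\sqrt{2\log(1/u)}$. Consequently,
\begin{equation}\label{eq:level1}
\sum_j\frac{I_j^2}{(u+\theta)^2}\le\frac{2u^2\log(1/u)}{p^2(u+\theta)^2}\le CL .
\end{equation}

Let $(x,R)$ be regular, with $R>\rho(x)$. Condition on $\omega$ and on the $\eta_j$ outside $B(x,2R)$. Write $v$ and $v^\pm$ for the resulting probabilities of $A$ and $A_R^\pm$. By Proposition \ref{prop:switch}(i), the extra conditioning does not affect $\cC^\pm(x,R)$. The Harris inequality, \eqref{eq:rings} and \eqref{eq:shield} give
\[
v\ge e^{-\eps R}v^+,\qquad 1-v\ge e^{-\eps R}(1-v^-).
\]
In particular,
\begin{equation}\label{eq:lower}
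u\ge e^{-\eps R}u_R^+ .
\end{equation}
Moreover, $v^+-v^-\le\min(v^+,1-v^-)\le2e^{\eps R}v(1-v)$. Here $v(1-v)$ is the conditional variance of $\mathbf 1_A$. The Efron--Stein inequality for the switches in $B(x,2R)$ therefore gives
\[
u_R^+-u_R^-\le2e^{\eps R}\sum_{j\subset B(x,2R)}I_j .
\]
Take $R=16r$, apply the Cauchy--Schwarz inequality and \eqref{eq:level1}, and use $\Delta_R\le1$ for irregular pairs. For all scales $r\ge r_0$ we obtain
\begin{equation}\label{eq:good}
\sum_x\E\big[\mathbf 1_{\{\rho\le r\}}\Delta_{16r}(x)^2\big]\le Ce^{48\eps r}L .
\end{equation}

\subsubsection{Rare environments}
Define
\[
\Phi(r)=\sum_x\E\big[\Delta_{16\max(\rho,r)}(x)^2\big].
\]
Since $\rho$ has exponential tails, $\Phi(r)\le C_Qr^2$ for some constant depending on $Q$. We claim that, for $r>r_0$,
\begin{equation}\label{eq:rare}
\sum_x\E\big[\mathbf 1_{\{\rho=r\}}\Delta_{16r}(x)^2\big]\le3e^{-\kappa r}\Phi(16r).
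\end{equation}
To see this, obtain $\xi'$ from $\xi$ by resampling all of $B(x,16r)$. Let $r'=\max(\rho',16r)$, where $\rho'$ is the radius of $x$ in $\xi'$. On $\{\rho=r\}$, monotonicity and Lemma \ref{lem:same} give
\[
\Delta_{16r}(x;\xi)\le\Delta_{16r'}(x;\xi)=\Delta_{16r'}(x;\xi').
\]
The event $\{\rho=r\}$ implies that $r$ is bad for $x$ in $\xi$, and the latter event is independent of $\xi'$. This proves \eqref{eq:rare}.

By \eqref{eq:good} and \eqref{eq:rare},
\[
\Phi(r)\le Ce^{48\eps r}L+3\sum_{r'>r}e^{-\kappa r'}\Phi(16r'),
\]
where the sum is over scales. Hence the finite number $\Phi^*=\sup_{r\ge r_0}e^{-48\eps r}\Phi(r)$ satisfies
\[
\Phi^*\le CL+3\Phi^*\sum_{r'>r_0}e^{-(\kappa-768\eps)r'} .
\]
We fix $r_0$ so large that the last term is at most $\Phi^*/2$. Then
\begin{equation}\label{eq:Phi}
\Phi(r)\le Ce^{48\eps r}L .
\end{equation}

\subsubsection{The variance}
Let $u'$ and $\varphi'$ be the values obtained after resampling the single variable $\xi_x$. Let $r$ be the larger of the two radii of $x$, and put $R=16r$. By Lemma \ref{lem:same}, both $u$ and $u'$ lie in $[u_R^-,u_R^+]$. If $(x,R)$ is regular, then \eqref{eq:lower} applies to both, so
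\[
|\varphi-\varphi'|\le\frac{|u-u'|}{\min(u,u')+\theta}\le e^{\eps R}\Delta_R(x).
\]
For an irregular pair we use $|\varphi-\varphi'|\le2L$. The two configurations are exchangeable, so at the price of a factor $2$ we may assume that $r=\rho(x)$. The Efron--Stein inequality for the variables $\xi_x$ now gives
\[
\Var\varphi\le\sum_x\E\big[e^{32\eps\rho}\Delta_{16\rho}(x)^2\big]+CL^2\sum_{r\ge cs_0}r^2e^{-\kappa r},
\]
provided that $cs_0>r_0$. By \eqref{eq:rare} and \eqref{eq:Phi}, the first sum is at most
\[
e^{32\eps r_0}\Phi(r_0)+CL\sum_{r>r_0}e^{-(\kappa-800\eps)r}\le CL .
\]
This proves \eqref{eq:var}, and with it Proposition \ref{prop:quenched}. \qed

\end{document}
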